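\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\theoremstyle{definition}
\newtheorem{result}{Result}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corol}[theorem]{Corollary}
\newtheorem{example}[theorem]{Example}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\K}{\mathcal K}
\newcommand{\LL}{\mathcal L}
\newcommand{\PP}{\mathbb P}
\newcommand{\fS}{\mathfrak S}
\newcommand{\adj}[1]{\langle #1\rangle}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\GSp}{GSp}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\End}{End}

\title{Rational invariants of algebraic curves and hypersurfaces\\ in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
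\maketitle

\begin{abstract}
In this paper, we study the field of rational invariants of forms of degree $d\geq3$ in $n\geq3$ variables, that is, the function field of the moduli space of hypersurfaces. This field is conjectured to be purely transcendental. We work over an algebraically closed field of characteristic $p$ with $0<p\leq d$, and prove the conjecture for plane curves of every such degree. We also prove it in every dimension when $d$ is prime to $n$, leaving out only cubic forms in seven or eight variables in characteristic two. In particular, the moduli space of plane sextics is rational in characteristics $2$, $3$ and $5$, and that of cubic threefolds is rational in characteristics $2$ and $3$. When $n$ divides $d$ and $d>3p$, we reduce the question to the invariants of a pair of matrices.
\end{abstract}

\section{Introduction}

The projective equivalence problem asks whether two forms of degree $d$ in $n$ variables differ by a linear change of variables. For generic forms it is solved by any set of generators of the field $\K_{n,d}$ of rational $\GL_n$-invariants. The most economical solution would be a set of \emph{algebraically independent} generators, since their values would be free coordinates on the generic equivalence classes. Such a set exists exactly when the moduli space of hypersurfaces of degree $d$ in $\PP^{n-1}$ is rational. This is conjectured to hold for all $n$ and $d$ \cite[p.~162]{Dol03}.

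For complex plane curves, Kogan, Ruddy and Vinzant \cite{KRV} solve the equivalence problem by differential signatures. The coefficients of their super-signature polynomial give a redundant set of generators of $\K_{3,d}$, and they recall that finding generators was a central goal of classical invariant theory. After the work of Shepherd-Barron \cite{SB}, Katsylo \cite{Kat89,Kat96}, and B\"ohning, Graf von Bothmer and Kr\"oker \cite{BB,BBK}, the complex field $\K_{3,d}$ is known to be rational unless
\[
d=6,7,8,11,12,14,15,16,18,20,23,24,26,32,48 .
\]
Stable rationality is easier to establish, see for instance \cite{LS}. In positive characteristic, the closest earlier work is that of Dolgachev and Duncan \cite{DD}, who prove that the moduli space of cubic surfaces is rational in every characteristic.

In this paper the ground field $k$ is algebraically closed of characteristic $p>0$, and $n,d\geq3$. Our first result concerns curves.

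\begin{result}
The moduli space of plane curves of degree $d$ is rational for every $d\geq p$. See Theorem~\ref{thm:curves}.
\end{result}

In characteristics $2$, $3$ and $5$ this includes all fifteen degrees listed above. The method also works in any number of variables.

\begin{result}
If $d\geq p$ and $\gcd(n,d)=1$, then the moduli space of hypersurfaces of degree $d$ in $\PP^{n-1}$ is rational, except possibly for $(n,d,p)=(7,3,2)$ and $(8,3,2)$. See Theorem~\ref{thm:coprime}.
\end{result}

For $p=2$ and $p=3$ the condition $d\geq p$ is automatic. Thus in characteristic three the conjecture holds for every coprime pair $(n,d)$. At the opposite extreme, let $Z_n$ be the field of rational invariants of two $n\times n$ matrices under simultaneous conjugation.

\begin{result}
If $n\geq4$ divides $d$ and $d>3p$, then $\K_{n,d}$ is isomorphic to a purely transcendental extension of $Z_n$. See Theorem~\ref{thm:matrix}.
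\end{result}

The proofs start from the fact that, for $d\geq p$, the space of forms has a proper submodule $L$ built from $p$-th powers. We show that a generic form modulo $L$ already determines a moving frame, so that $L$ contributes free parameters to the moduli space. We exchange these parameters for a marked flag, triangle or point, and the marked problem has rational moduli. This exchange is a standard device for reducible representations \cite{BK,Dol87,BBB}. When $p>d$ or $p=0$ the space of forms is irreducible, and \emph{we settle no new case over $\mathbb C$}.

Section~\ref{sec:frames} reviews the facts we need about free actions and proves a criterion for rationality. Section~\ref{sec:frob} verifies it outside a finite list of triples $(n,d,p)$, with a separate normalization argument for $d=p$. Section~\ref{sec:small} treats the small triples, which include plane quartics and cubic threefolds, and completes the proofs of the first two results.

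\section{Moving frames and rational invariants}\label{sec:frames}

In Section~\ref{sec:known} we collect known results on generically free actions. In Section~\ref{sec:mf} we use a frame of covariants to compare fields of invariants (Lemma~\ref{lem:frame}). In Section~\ref{sec:crit} we derive the rationality criterion (Proposition~\ref{prop:crit}).

\subsection{Generically free actions}\label{sec:known}

Varieties are irreducible, and stabilizers are understood as group schemes. An action is \emph{generically free} if the stabilizer is trivial on a dense open set. A field is \emph{rational} if it is purely transcendental over $k$. We write $F\adj m$ for a field $F$ with $m$ independent variables adjoined.

\begin{proposition}\label{prop:known}
Let $H$ be a smooth linear algebraic group.
\begin{enumerate}
\item (No-name lemma.) If $H$ acts generically freely on $Y$, then a dense open subset of $Y$ is an $H$-torsor over a variety, and equivariant vector bundles descend to that variety. Hence $k(Z)^H=k(Y)^H\adj m$ for every equivariant affine bundle $Z\to Y$ of rank $m$.
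\item (Slices.) If $H'\subset H$ is a smooth closed subgroup and $Y\dashrightarrow H/H'$ is an equivariant rational map with fiber $\Sigma$ over the base point, then $k(Y)^H=k(\Sigma)^{H'}$.
\item (Miyata's lemma.) If $H(k)$ acts on a field $F(z)$, with $z$ transcendental, and preserves $F$ and $F+Fz$, then $F(z)^H$ is $F^H$ or $F^H\adj1$.
\end{enumerate}
\end{proposition}

See \cite{BF,Dol87} for the first two parts and \cite{Miy} for the third. We also use the following consequence of the classification of generic stabilizers by Guralnick and Lawther \cite{GL} and by Garibaldi and Guralnick \cite{GG2,GG}.

\begin{theorem}\label{thm:GG}
Let $n\geq3$, let $X$ be a simple $\SL_n$-module with central kernel and $\dim X\geq n^2$, and let $\Gamma$ be the image of $\SL_n$ in $\GL(X)$.
\begin{enumerate}
\item If the highest weight of $X$ is not $p$-restricted, then the stabilizer in $\Gamma$ of a generic vector is finite and reduced.
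\item The action of $\Gamma$ is generically free, except possibly when $\dim X=n^2$ or $(n,\dim X)$ is one of $(3,10)$, $(4,19)$, $(4,20)$, $(4,24)$, $(8,70)$, $(9,84)$.
\end{enumerate}
\end{theorem}

The next lemma lets us apply this theorem to modules that are not simple.

\begin{lemma}\label{lem:ss}
Let $\Gamma$ be a connected semisimple group, $Q$ a $\Gamma$-module, and $Q_0$ the direct sum of its composition factors. If $\Gamma$ acts generically freely on $Q_0$, then it acts generically freely on $Q$.
\end{lemma}

\begin{proof}
Choose a dense open $U\subset Q_0$ that is a $\Gamma$-torsor over an affine variety. Then $U$ is affine, so its complement is the zero set of one polynomial. This polynomial is invariant, because $\Gamma$ is connected and has no characters. Hence the orbits in $U$ are closed in $Q_0$.

Rescaling a basis adapted to a composition series gives an action on $Q\times\mathbb A^1$ whose fiber is $Q_0$ over $0$ and $Q$ elsewhere. The points with closed orbit and finite stabilizer form an open set, which contains $U$. The action on this set is proper \cite[Cor.~2.5]{GIT}, so the stabilizer scheme is finite over it, and the locus where it has length one is open. This locus contains $U$ and therefore meets a fiber isomorphic to $Q$.
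\end{proof}

\subsection{Rational moving frames}\label{sec:mf}

Let $E$ be the space of linear forms in $x_1,\dots,x_n$, and put
\[
S^j=\mathrm{Sym}^jE,\quad V=S^d,\quad G=\GL(E),\quad \overline G=G/\mu_d,\quad \Gamma=\SL(E)/\mu_{\gcd(n,d)}.
\]
Thus $\K_{n,d}=k(V)^G$. Let $B\subset G$ be the group of upper triangular matrices and $N\subset G$ the group of monomial matrices.

\begin{definition}
A $G$-variety $Y$ is \emph{admissible} if $\SL(E)$ acts on it through a generically free action of $\Gamma$, and the scalar matrices act non-trivially on $k(Y)^\Gamma$.
\end{definition}

A generically free $\overline G$-variety is admissible. So is a quotient module $Q$ of $V$ with $\dim Q\geq n^2$ on which $\Gamma$ acts generically freely, since $Q$ then carries a non-constant $\Gamma$-invariant polynomial.

\begin{lemma}\label{lem:frame}
Let $Y$ be admissible. Then $k(Z)^G=k(Y)^G\adj{\dim Z-\dim Y}$ in each of the following cases:
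\begin{enumerate}
\item[(a)] $Z\to Y$ is a $G$-equivariant affine bundle on which $\SL(E)$ acts through $\Gamma$;
\item[(b)] $\gcd(n,d)=1$ and $Z=Y\times G/B$;
\item[(c)] $n=3$ and $Z=Y\times G/N$.
\end{enumerate}
\end{lemma}

\begin{proof}
Call a function or a section \emph{homogeneous} if it is an eigenvector for the scalar matrices. A $G$-equivariant vector bundle on which $\SL(E)$ acts through $\Gamma$ descends to a smooth model of $Y/\Gamma$, together with the action of the scalars. On an affine open subset stable under this torus, its sections form a graded module over a graded ring. Hence the bundle has a rational basis of homogeneous $\Gamma$-invariant sections. Likewise $k(Y)^\Gamma=k(Y)^G(t)$, where $t$ is homogeneous of least positive degree.

It suffices to write $k(Z)=k(Y)(z_1,\dots,z_m)$, with $m=\dim Z-\dim Y$ and with homogeneous $\Gamma$-invariant $z_i$. Indeed, $k(Z)^G$ is then generated over $k(Y)^G$ by the Laurent monomials of degree zero in $t,z_1,\dots,z_m$, and these form a lattice of rank $m$.

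(a) Take a homogeneous invariant basis $1,z_1,\dots,z_m$ of the functions that are affine on the fibers.

(b) Here $\Gamma=\SL(E)$, so $Y\times E$ has a homogeneous invariant basis. In this moving frame, a generic flag is spanned by the columns of a unique lower unitriangular matrix. Take its entries as the $z_i$.

(c) We adapt the classical proof that the variety of maximal tori is rational. The variety $G/N$ parametrizes the subalgebras $D\subset\End(E)$ isomorphic to $k^3$. A homogeneous invariant basis of $Y\times\End(E)$ gives nine coordinates, three of which restrict to a basis of $D^*$ for generic $(y,D)$. Some member $\delta(y,D)$ of the dual basis of $D$ is not scalar. It has three distinct eigenvalues. Otherwise it would single out an eigenline of $D$, and so give a rational section of the irreducible triple cover of $Y\times G/N$ formed by the eigenlines. Thus $D=k[\delta]$, and the six remaining coordinates of $\delta$ serve as the $z_i$.
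\end{proof}

\subsection{A criterion for rationality}\label{sec:crit}

Let $L\subset V$ be a proper submodule and $Q=V/L$. Let $\LL\subset Q^\circ\times L$ be a $G$-equivariant subbundle of rank $s$ over a dense open set $Q^\circ\subset Q$. Over each $q\in Q^\circ$, identify two forms when their difference lies in $\LL_q$. This gives an affine bundle $Y\to Q^\circ$, which we denote by $Y=V/\LL$. An open subset of $V$ is an affine bundle of rank $s$ over $Y$. In most applications $\LL_q=L$, and then $Y=Q$.

\begin{proposition}\label{prop:crit}
Suppose that $Y=V/\LL$ is admissible. Then $\K_{n,d}$ is rational in each of the following cases:
\begin{enumerate}
\item[(a)] $\gcd(n,d)=1$ and $s\geq\binom n2$;
\item[(b)] $n=3$, $3\mid d$, $d\geq6$, $s\geq6$, and some monomial outside $L$ has three distinct exponents, two of which are consecutive.
\end{enumerate}
\end{proposition}

\begin{proof}
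By Lemma~\ref{lem:frame}(a), $\K_{n,d}=k(Y)^G\adj s$.

(a) By Lemma~\ref{lem:frame}(b), $k(Y)^B\cong k(Y)^G\adj{\binom n2}$, so it is enough to show that $k(Y)^B$ is rational. The group $B$ acts triangularly on $Q^*$ and on $V^*$. It therefore preserves a complete flag, starting with the constants, in the $k(Q)$-space of functions affine on the fibers of $V\to Q$. This induces such a flag in the subspace of functions defined on $Y$. Thus $k(Y)$ is built from $k$ by a chain of extensions to which Miyata's lemma applies.

(b) By Lemma~\ref{lem:frame}(c), $\K_{3,d}\cong k(Y)^N\adj{s-6}$. Let $Q_1$ be the six-dimensional $N$-summand of $Q$ spanned by the permutations of the given monomial. Their exponent vectors generate the lattice of all vectors with sum divisible by $d$. Moreover, $\fS_3$ acts faithfully on the relations among these vectors, since over $\mathbb Q$ the relations form the sum of the sign and standard representations. Hence $N/\mu_d$ acts generically freely on $Q_1$. The no-name lemma for $Y\to Q\to Q_1$ gives
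\[
\K_{3,d}\cong k(Q_1)^N\adj{\dim V-12},\qquad \dim V-12\geq16 .
\]

Let $W$ be the direct sum of the character $\det^{d/3}$ and the space of matrices $(a_{ij})$ with zero diagonal, on which $N$ acts by conjugation. The group $N/\mu_d$ acts generically freely on $W$ as well, so $k(Q_1)^N\adj7\cong k(W)^N\adj6$. We compute $k(W)^N$ following Formanek \cite{For3}. The torus invariants are generated by
\[
p_1=a_{23}a_{32},\quad p_2=a_{13}a_{31},\quad p_3=a_{12}a_{21},\quad u=a_{12}a_{23}a_{31},\quad u'=a_{21}a_{32}a_{13},
\]
with $uu'=p_1p_2p_3$. Put $t=p_1+p_2+p_3$, $r_i=p_i/t$, $w=u/t$ and $w'=u'/t$. Since $ww'=t\,r_1r_2r_3$, the field of torus invariants is $k(r_1,r_2)(w,w')$. The group $\fS_3$ permutes the $r_i$, with rational field of invariants, and acts linearly on $w,w'$. By the no-name lemma, $k(W)^N$ is rational.
\end{proof}

\section{The Frobenius submodule of the space of forms}\label{sec:frob}

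From now on $d\geq p$. In Section~\ref{sec:free} we choose $L$ and show that $V/L$ is admissible outside a finite list (Proposition~\ref{prop:free}). We deduce rationality for $d>p$ in Section~\ref{sec:large} and for $d=p$ in Section~\ref{sec:dp}.

\subsection{Forms modulo the Frobenius submodule}\label{sec:free}

Write $M^{(1)}$ for the Frobenius twist of a module $M$. We identify $(S^j)^{(1)}$ with the space of $p$-th powers of forms of degree $j$. Let $T^j$ be the degree $j$ part of $k[x_1,\dots,x_n]/(x_1^p,\dots,x_n^p)$, for $0\leq j\leq n(p-1)$. The monomials of $T^j$ have distinct weights and are connected by the operators $x_a\partial/\partial x_b$. Hence $T^j$ is simple, and its highest weight is $p$-restricted. The sequence $\dim T^j$ is symmetric and unimodal, and multiplication gives a perfect pairing $T^j\times T^{n(p-1)-j}\to\det^{p-1}$.

Write $d=pe+r$ with $0\leq r<p$. The powers of the ideal $(x_1^p,\dots,x_n^p)$ define a well-known filtration of $V$ (see \cite{Doty}), with layers
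\begin{equation}\label{eq:layers}
T^{d-pj}\otimes(S^j)^{(1)},\qquad 0\leq j\leq e .
\end{equation}

\begin{definition}
The \emph{Frobenius submodule} of $S^d$ is the bottom layer $L_d=S^r\cdot(S^e)^{(1)}$. It is spanned by the monomials whose exponents, after reduction to the range $0,\dots,p-1$ modulo $p$, have sum $r$.
\end{definition}

We call a triple $(n,d,p)$ \emph{small} if it is one of
\begin{equation}\label{eq:small}
(n,3,2)\text{ with }n\leq9;\qquad (n,d,3)\text{ with }n\leq4,\ d\leq5;\qquad (3,7,2),\ (3,8,3),\ (3,9,5),\ (4,4,2).
\end{equation}
For every other triple we put $L=L_d$, with one modification:
\begin{equation}\label{eq:modL}
L=S^r\cdot L_e^{(1)}\quad\text{if $p=2$ and $(n,d)$ is $(3,4)$, $(4,5)$, or $(3,d)$ with $d$ odd.}
\end{equation}

\begin{proposition}\label{prop:free}
If $(n,d,p)$ is not small, then $Q=V/L$ is admissible.
\end{proposition}

\begin{proof}
In each case below $\dim Q\geq n^2$, so we only have to show that $\Gamma$ acts generically freely.

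Suppose first that $d<2p$, so that $Q=T^d$ is simple. If $p=2$, then $n\geq10$ and $\dim Q=\binom n3>n^2$. If $p$ is odd, unimodality gives
\[
\dim Q\geq\dim T^3\geq\tbinom{n+2}3-n\ \ (n\geq5),\qquad \dim Q\geq\dim T^5\geq52\ \ (n=4),\qquad \dim Q\geq\dim T^4=15\ \ (n=3).
\]
In all these cases Theorem~\ref{thm:GG}(2) applies.

Now let $d\geq2p$. Call a composition factor \emph{mixed} if it has the form $A\otimes A'^{(1)}$, where $A$ and $A'$ are simple and non-trivial for $\SL_n$, and $A$ is restricted. Such a product is simple by Steinberg's tensor product theorem, and its generic stabilizer is finite and reduced by Theorem~\ref{thm:GG}(1). The abstract group $\Gamma(k)$ acts faithfully on every non-trivial composition factor of $V$. By Lemma~\ref{lem:ss}, we are therefore done if $Q$ has a mixed factor and a second non-trivial factor.

This happens in the cases \eqref{eq:modL}. For $(n,d)=(3,4)$ and $(4,5)$, the two factors are $T^{r+2}\otimes E^{(1)}$ and $S^r\otimes(T^2)^{(1)}$. For $n=3$ and $d$ odd, $Q$ has the subquotients $E\otimes(S^e/L_e)^{(1)}$ and $\det\otimes(S^{e-1})^{(1)}$. The first has a mixed factor, because $e\neq3$ and so $S^e/L_e$ contains a monomial of non-zero $\SL_3$-weight, namely $x_1^{e-1}x_2$ or $x_1^{e-2}x_2x_3$.

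In the remaining cases $r+p<n(p-1)$, so the layer $X=T^{r+p}\otimes(S^{e-1})^{(1)}$ of $Q$ has a mixed factor. If $S^{e-1}$ is not simple, then $X$ has a second non-trivial factor. Otherwise $X$ is simple, and its dimension is a product of two integers that are at least $n$. Theorem~\ref{thm:GG}(2) then applies to $X$ unless $e=2$ and either $\dim T^{r+p}=n$, or $n=4$ and $\dim T^{r+p}\leq6$. This leaves $(3,4,2)$, $(4,5,2)$, $(3,8,3)$ and $(4,4,2)$. The first two were treated above and the last two are small.
\end{proof}

\subsection{Forms of degree greater than $p$}\label{sec:large}

\begin{corol}\label{cor:large}
Suppose that $d>p$ and $(n,d,p)$ is not small. If $\gcd(n,d)=1$ or $n=3$, then $\K_{n,d}$ is rational.
\end{corol}

\begin{proof}
Since $r\geq1$ or $e\geq2$, we have $\dim L_d\geq\binom{n+1}2$. The module \eqref{eq:modL} has dimension $3$ if $(n,d)=(3,4)$, and at least $n^2$ otherwise. If $\gcd(n,d)=1$, we apply Proposition~\ref{prop:crit}(a) with $Y=Q$.

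If $n=3$ and $d=3m$, we apply Proposition~\ref{prop:crit}(b) to the monomial with exponents
\[
\begin{cases}
(3,\,2,\,d-5)&\text{if }p=2,\\
(p-1,\,p-2,\,d-2p+3)&\text{if }p\geq3\text{ and }d\geq2p-3,\\
(m+1,\,m,\,m-1)&\text{if }p<d<2p-3.
\end{cases}
\]
The exponents are distinct because $3\mid d$. When $L=L_d$, their residues have sum at least $p$, so the monomial lies outside $L$. When $p=2$ and $d$ is odd, the monomial is $x_1(x_1x_2x_3^{e-2})^2$, and $x_1x_2x_3^{e-2}\notin L_e$.
\end{proof}

\begin{example}
Consider plane sextics in characteristic $5$. Here $L$ is spanned by the nine monomials $x_ix_j^5$, and $Q=T^6$ has dimension $19$. The field $k(Q)^G$ has transcendence degree $10$, and $\K_{3,6}=k(Q)^G\adj9$. We do not decide whether $k(Q)^G$ is itself rational. Six of the nine free parameters are exchanged for a triangle in the plane, which reduces the group to $N$.
\end{example}

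\begin{theorem}\label{thm:matrix}
If $n\geq4$ divides $d$ and $d>3p$, then $\K_{n,d}$ is isomorphic to a purely transcendental extension of $Z_n$.
\end{theorem}

\begin{proof}
The triple is not small and $L=L_d$. Either $e\geq4$, or $e=3$ and $r\geq1$, so $\dim L\geq\binom{n+3}4\geq2n^2$. By Lemma~\ref{lem:frame}(a),
\[
\K_{n,d}\cong k\bigl(Q\times\End(E)^2\bigr)^G\adj{\dim L-2n^2}.
\]
The group $\PGL_n$ acts generically freely on $\End(E)^2$ and linearly on $Q\otimes\det^{-d/n}$. By the no-name lemma, $k(Q\times\End(E)^2)^G=k(\PP(Q)\times\End(E)^2)^{\PGL_n}=Z_n\adj{\dim Q-1}$.
\end{proof}

In particular, if $Z_n$ is stably rational, then $\K_{n,d}$ is rational for all large multiples $d$ of $n$.

\subsection{Forms of degree $p$}\label{sec:dp}

When $d=p$, the submodule $L=E^{(1)}$ provides only $n$ parameters. We exchange them for a marked point and normalize the Taylor expansion there, as in the classical moving frame method.

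\begin{proposition}\label{prop:dp}
If $p\geq3$ does not divide $n$ and $(n,p)\neq(4,3)$, then $\K_{n,p}$ is rational.
\end{proposition}

\begin{proof}
The triple is not small. Applying Lemma~\ref{lem:frame}(a) to $V\to Q$ and to $Q\times E^*\to Q$, we get $\K_{n,p}\cong k(Q)^H$, where $H$ is the stabilizer of a non-zero vector of $E^*$. Rename the variables $z,x,y_1,\dots,y_m$, with $m=n-2$, so that $H$ consists of the linear changes of $(x,y)$ combined with the shifts $z\mapsto z+\ell(x,y)$. An element of $Q$ has the form
\[
z^{p-1}f_1(x,y)+z^{p-2}f_2(x,y)+\dots+f_p(x,y),
\]
where $f_p$ is taken modulo $p$-th powers.

A shift replaces $f_2$ by $f_2-\ell f_1$. Since $p$ is odd, we can normalize $f_1=x$ and $f_2=q(y)=\sum y_i^2$. The stabilizer of this pair is the smooth group of substitutions
\[
x\mapsto x,\quad y\mapsto Ay+bx,\quad z\mapsto z+\ell,\qquad A\in\mathrm O_m,\quad b\in k^m,\quad x\ell=q(Ay+bx)-q(y).
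\]
Write $f_3=c(y)+xq'(y)+x^2\ell'(y)+ax^3$. For $A=1$, the substitution replaces $c$ by $c-4(b\cdot y)\,q$. It therefore replaces the Laplacian $\Delta c$, which is well defined modulo cubes when $p=3$, by $\Delta c-8n\,(b\cdot y)$. As $8n\neq0$ in $k$, we can normalize $\Delta c=0$, and the remaining group is $\mathrm O_m$.

This group acts linearly on the normalized forms, and the pair $(q',\ell')$ is a quotient of that representation. Diagonalizing $q'=\sum\lambda_iy_i^2$ reduces $\mathrm O_m$ to the signed permutations. Hence the action on pairs is generically free, with field of invariants $k(\lambda_1,\dots,\lambda_m,\ell_1'^2,\dots,\ell_m'^2)^{\fS_m}$. This field is rational by the no-name lemma, and a second application of that lemma finishes the proof.
\end{proof}

\section{Curves and hypersurfaces of small degree}\label{sec:small}

In this section we treat the small triples \eqref{eq:small}. Throughout, $L=L_d$ and $Q=V/L$. In Section~\ref{sec:classical} we use normal forms for three classical moduli spaces. In Section~\ref{sec:sub} we handle five more triples by choosing a proper subbundle $\LL$. The main theorems are assembled in Section~\ref{sec:main}.

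\subsection{Cubic threefolds, cubic surfaces and plane quartics}\label{sec:classical}

\begin{proposition}\label{prop:threefold}
In characteristic $2$, the field $\K_{5,3}$ is rational.
\end{proposition}

\begin{proof}
Here $Q=\Lambda^3E\cong\Lambda^2E^*\otimes\det$. Use the variables $x,y_1,\dots,y_4$. The class of $x(y_1y_2+y_3y_4)$ has an open orbit. Its stabilizer is the smooth group of substitutions $x\mapsto\nu^{-1}x$, $y\mapsto Ay+bx$, where $A\in\GSp_4$ has multiplier $\nu$. The forms lying over this class are
\[
\sum c_{ij}y_iy_j^2+x\Bigl(y_1y_2+y_3y_4+\sum q_jy_j^2\Bigr)+x^2\ell(y)+ax^3 .
\]
The translation by $b$ replaces $q_j$ by $q_j+\sum_ic_{ij}b_i$. Thus, over the variety $\mathcal C$ of invertible matrices $(c_{ij})$, a unique translation makes all $q_j$ zero. The quotient by translations is a $\GSp_4$-equivariant affine bundle over $\mathcal C$, with the five coordinates $(\ell,a)$.

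By Lang's theorem, $\GL_4$ is transitive on $\mathcal C$, with finite reduced stabilizer $\mathrm U_4(2)$. A non-scalar element of this finite group moves a generic point of $\PP(\Lambda^2k^4)$. Hence $\GSp_4/\mu_3$ acts generically freely on $\mathcal C$, and $\K_{5,3}=F\adj5$ with $F=k(\mathcal C)^{\GSp_4}$.

The module $k^4\otimes\nu$ is trivial on $\mu_3$. It descends to an $F$-vector space with a symplectic form defined up to a scalar, whose variety of isotropic flags is rational over $F$ of dimension $4$. Therefore $F\adj4$ is isomorphic to the field of invariants of a Borel subgroup of $\GSp_4$ on $\mathcal C$. That field is rational by Miyata's lemma.
\end{proof}

The next statement recovers a case of \cite{DD}. We will reuse its description of the open orbit.

\begin{lemma}\label{lem:surface}
Let $n=4$ and $p=3$. Then $\PGL_4$ has an open orbit in $\PP(T^3)$ whose stabilizer is $\fS_5$, acting on $E$ by its standard representation. Moreover, $\K_{4,3}$ is rational.
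\end{lemma}

\begin{proof}
Let $E$ be spanned by $x_1,\dots,x_5$ with $\sum x_i=0$, and let $c$ be their third elementary symmetric function. The critical scheme of $c$ in $\PP^3$ depends only on the class of $c$ in $T^3$. It is given by $x_1^2=\dots=x_5^2$, so it consists of five reduced points, the permutations of $[1:1:1:1:-1]$. They form a projective frame. Hence the stabilizer of $[c]$ is $\fS_5$, and the orbit is open since $\dim\PP(T^3)=15$. Taking the slice $c+E^{(1)}$, we obtain $\K_{4,3}=k(E^{(1)})^{\fS_5}$, which is generated by four elementary symmetric functions.
\end{proof}

\begin{proposition}\label{prop:quartic}
In characteristic $3$, the field $\K_{3,4}$ is rational.
\end{proposition}

\begin{proof}
Here $Q=T^4\cong(S^2)^*\otimes\det^2$. The class of $(x_1^2+x_2^2+x_3^2)^2$ is a non-degenerate quadric, so it has an open orbit, with stabilizer $\SO_3$ in $\overline G$. Thus $\K_{3,4}=k(L)^{\SO_3}$. Write an element of $L$ as $\sum a_{ij}x_ix_j^3$. Then $g\in\SO_3$ sends $A=(a_{ij})$ to $gA(g^{(1)})^{T}$, and $AA^T$ to $gAA^Tg^T$.

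Diagonalizing $AA^T$ reduces the group to the signed permutation matrices of determinant one. They form a group $\fS_4$, which acts on $A$ by conjugation. The slice is open in the irreducible six-dimensional set of products $DO$, with $D$ diagonal and $O\in\SO_3$. As in Katsylo's treatment of binary forms (see \cite{Dol87}), its equations are linear in some of the variables. Namely, the three equations $(AA^T)_{ij}=0$, $i<j$, are linear in $a_{11},a_{22},a_{33}$, with determinant $a_{12}a_{23}a_{31}+a_{21}a_{32}a_{13}$. This is non-zero when $O$ is a cyclic permutation matrix. Hence the slice projects birationally and equivariantly onto the space of off-diagonal entries.

The sums $s_{ij}=a_{ij}+a_{ji}$ define a faithful three-dimensional quotient of this $\fS_4$-module. Its invariants are generated by $s_{12}s_{13}s_{23}$ and the first two elementary symmetric functions of the $s_{ij}^2$. The no-name lemma completes the proof.
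\end{proof}

\subsection{Subbundles of the Frobenius submodule}\label{sec:sub}

An element $X\in\End(E)$ acts on forms as a derivation. For an operator $\xi$ given by an element of $G$ or of $\End(E)$, let $\rho(\xi)$ be the least rank of $\xi-\lambda$ on $L\oplus Q$, over all $\lambda\in k$.

\begin{lemma}\label{lem:count}
If $\rho(\xi)\geq s+n^2$ for all non-scalar elements of $G$ and of $\End(E)$, then $\overline G$ acts generically freely on $V/\LL$.
\end{lemma}

\begin{proof}
Let $f\in V$ have image $q\neq0$ in $Q^\circ$. Suppose that the stabilizer of the class of $f$ has a non-trivial $k$-point or a non-zero Lie algebra. Then $(\xi-\lambda)f\in\LL_q$ for some non-scalar $\xi$ and some eigenvalue $\lambda$ of $\xi$ on $Q$. For fixed $(\xi,\lambda)$, this condition puts $q$ in the kernel of $\xi-\lambda$ on $Q$. Given $q$, it puts $f$ in an affine space of dimension at most $s+\dim\ker(\xi-\lambda)|_L$. It therefore has codimension at least $\rho(\xi)-s\geq n^2$ in $V$. Up to scaling, the pairs $(\xi,\lambda)$ depend on at most $n^2-1$ parameters.
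\end{proof}

To estimate $\rho(\xi)$, suppose first that $\xi$ has two distinct eigenvalues on $E$. Passing to its semisimple part does not increase $\rho$, so we may take it diagonal, with different eigenvalues on $x_1$ and $x_2$. Arrange the monomials in strings with fixed exponents of $x_3,\dots,x_n$. Neighbors in a string have different eigenvalues, so
\begin{equation}\label{eq:rho1}
\rho(\xi)\geq\rho_1=\sum_{j=0}^d\Bigl\lfloor\frac{j+1}2\Bigr\rfloor\binom{d-j+n-3}{n-3}.
\end{equation}
Otherwise we may take $\xi$ unipotent or nilpotent. The closure of its conjugacy class then contains the transvection $x_2\mapsto x_2+x_1$, or the derivation $x_1\partial/\partial x_2$. The latter is a limit of multiples of conjugates of the transvection minus the identity. In both cases $\rho(\xi)\geq\rho_2$, where $\rho_2$ is the rank of $x_1\partial/\partial x_2$ on $L\oplus Q$.

\begin{proposition}\label{prop:five}
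The field $\K_{n,d}$ is rational for $(n,d,p)=(3,8,3)$, $(3,9,5)$, $(4,5,3)$, $(3,7,2)$ and $(3,5,3)$.
\end{proposition}

\begin{proof}
In each case we construct $\LL$ of rank $s\geq6$ such that $\overline G$ acts generically freely on $V/\LL$. Proposition~\ref{prop:crit} then applies. For $(3,9,5)$ we use its part (b), with the monomial $x_1^4x_2^3x_3^2$.

\smallskip\noindent\emph{Case $(3,8,3)$.} Up to a character, $Q=\mathrm{Hom}(E,E^{(1)})$. By Lang's theorem, $\PP(Q)$ has an open orbit with stabilizer $\PGL_3(\mathbb F_3)$. As a module for $\GL_3(\mathbb F_3)$, we have $L\cong S^2\otimes S^2$. The symmetric tensors in the kernel of the product map to $S^4$ form a submodule of dimension $21-15=6$, which defines $\LL$. Here $\rho_1=20$ and $\rho_2\geq3\cdot6=18$, while $s+n^2=15$.

\smallskip\noindent\emph{Case $(3,9,5)$.} Up to a character, $Q=(S^3)^*$. An $\SL_3$-invariant polynomial on $Q$ of least positive degree is not a $p$-th power. Its differential at a generic $q$ is therefore a non-zero cubic $c_q\in S^3$. Put $\LL_q=c_q\cdot E\cdot E^{(1)}$, of rank $9$. Here $\rho_1=25$ and $\rho_2\geq10\cdot3=30$, while $s+n^2=18$.

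\smallskip\noindent\emph{Case $(4,5,3)$.} Comparing highest weights, we see that $Q=T^5$ is the module $T^3$ of $E^*$, up to a character. By Lemma~\ref{lem:surface}, $\PP(Q)$ has an open orbit with stabilizer $\fS_5$, for which $L\cong S^2\otimes E$. The differences $x_i^2-x_j^2$ span a copy of $E$ in $S^2$. Hence $L$ contains $\Lambda^2E$, which defines $\LL$ of rank $6$. The rank of $x_1\partial/\partial x_2$ is $4\cdot4$ on $L$ and $1+4+3$ on $Q$. Thus $\rho_2=24$ and $\rho_1=22=s+n^2$.

\smallskip\noindent\emph{Case $(3,7,2)$.} An element of $Q$ is the class of $x_1x_2x_3h^2$ with $h\in S^2$. For generic $h$, its image in $T^2=\Lambda^2E$ determines a plane $P\subset E$. Put $\LL_q=E\cdot(hP)^{(1)}$. This has rank $6$ and depends algebraically on the coefficients of $h^2$. We have $\rho_1=16$, while $s+n^2=15$.

A transvection $g$ is an involution, and $E$ is the sum of a free and a trivial module for it. The rank of $g-1$ is $4$ on $S^3$, hence $10+4$ on $L=E\otimes(S^3)^{(1)}$, and it is $2$ on $Q$. So $\rho(g)=16$, and the proof of Lemma~\ref{lem:count} excludes non-trivial $k$-points of the generic stabilizer. For a non-scalar $X\in\End(E)$, the space $L/\LL_q$ is a sum of eight copies of $E$. The condition $(X-\lambda)f\in\LL_q$ therefore has codimension at least $8$. Since $\dim\PP(\mathfrak{pgl}_3)=7$, the Lie algebra of the generic stabilizer vanishes too.

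\smallskip\noindent\emph{Case $(3,5,3)$.} Use the variables $x,y,z$. The class of $x^2y^2z$ has an open orbit in $Q\cong E^*\otimes\det^2$, and its stabilizer preserves the span of $x,y$. The quintics in $x,y$ therefore define $\LL$ of rank $6$. The points of $V/\LL$ over this class are
\[
az^5+z^4f_1+z^3f_2+z^2f_3+zf_4,
\]
where the $f_i$ are binary forms, $f_3$ is a cube, and $x^2y^2$ has coefficient $1$ in $f_4$. For $a\neq0$, a unique shift of $z$ makes $f_1=0$. Modulo $\mu_5$, the stabilizer then fixes $z$ and lies in the orthogonal group of $f_2$. The torus of this group has weights $\pm3$ on $f_3$ and $\pm2,\pm4$ on $f_4$, so it acts generically freely. Its reflections form a one-parameter family, and each fixes a set of codimension at least two. Hence the generic stabilizer is trivial.
\end{proof}

\subsection{The rationality theorems}\label{sec:main}

\begin{theorem}\label{thm:curves}
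Let $k$ be algebraically closed of characteristic $p>0$. For every $d\geq\max(p,3)$, the field $\K_{3,d}$ is rational.
\end{theorem}

\begin{proof}
For $d=3$ the field has transcendence degree one, and L\"uroth's theorem applies. The triples that are not small are covered by Corollary~\ref{cor:large} and Proposition~\ref{prop:dp}. The small triples with $n=3$ and $d>3$ are $(3,4,3)$, $(3,5,3)$, $(3,7,2)$, $(3,8,3)$ and $(3,9,5)$. They are covered by Propositions~\ref{prop:quartic} and~\ref{prop:five}.
\end{proof}

\begin{theorem}\label{thm:coprime}
Let $k$ be algebraically closed of characteristic $p>0$. Let $n\geq3$ and $d\geq\max(p,3)$ be coprime, and suppose that $(n,d,p)$ is neither $(7,3,2)$ nor $(8,3,2)$. Then $\K_{n,d}$ is rational.
\end{theorem}

\begin{proof}
By Corollary~\ref{cor:large}, Proposition~\ref{prop:dp} and Theorem~\ref{thm:curves}, we may assume that the triple is small and $n\geq4$. The triples $(5,3,2)$, $(4,3,3)$ and $(4,5,3)$ are covered by Proposition~\ref{prop:threefold}, Lemma~\ref{lem:surface} and Proposition~\ref{prop:five}. The only other one is $(4,3,2)$, the case of cubic surfaces, which is proved in \cite{DD}.
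\end{proof}

\section{Discussion and future directions}

In the cases covered above, $\binom{n+d-1}{d}-n^2$ invariants with no relations among them decide the equivalence of generic forms. The proofs use the Frobenius map in an essential way, and they do not lift to characteristic zero. \emph{It would be very interesting to find a substitute for the Frobenius submodule over $\mathbb C$, beginning with plane sextics and cubic threefolds.}

For cubics in seven or eight variables in characteristic two, the quotient $\Lambda^3E$ has smaller dimension than the group, so it does not determine a frame. \emph{We leave these two cases open}, along with quartic surfaces and cubic fourfolds, where $n$ and $d$ are not coprime.

Finally, our generators are obtained by descent and are not explicit. \emph{A natural next step is to write down covariants of low degree that give the moving frame on $V/L$}, and to compare the resulting invariants of plane curves with the coefficients of the super-signature polynomial of \cite{KRV}.

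\end{document}
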